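\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\one{{\bf 1}}
\def\epsilon{\varepsilon}
\def\fin{\hfill$\Box$\par\medskip}
\newtheorem{theo}{\bf Theorem}[section]
\newtheorem{lem}[theo]{\bf Lemma}
\newtheorem{prop}[theo]{\bf Proposition}
\newtheorem{defi}[theo]{\bf Definition}
\newtheorem{rem}[theo]{\bf Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Sobolev spaces and reverse Riesz inequalities\\ on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be the Laplacian of a weighted graph or of a Riemannian manifold, or the generator of any symmetric Dirichlet form. Without geometric assumptions, we characterize $\|L^{1/2}f\|_p$, $1<p<\infty$, in terms of the energy and the measure alone, and we obtain a Hardy-Sobolev space when $p=1$. For $1<p\le 2$, it follows that $L'\le L$ implies $\|L'^{1/2}f\|_p\le C_p\|L^{1/2}f\|_p$, and that the bounded functions in the $L^p$ domain of $L^{1/2}$ form an algebra. For $1<p<2$, we show that the reverse Riesz inequality is equivalent to a Lusin approximation property, is invariant under quasi-isometries, and is an open condition on $p$. Every open subset of $(1,2)$ occurs as its range of validity.
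\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Euclidean case}
We write $u\lesssim v$ if $u\le Cv$ with $C$ independent of the functions involved, and $u\sim v$ if $u\lesssim v\lesssim u$. The conjugate exponent of $p$ is $p'$.

For $1<p<\infty$, the homogeneous Sobolev space on $\R^n$ can be defined either by the gradient or by the square root of the Laplacian, since
\begin{equation}\label{eucl}
\|(-\Delta)^{1/2}f\|_p\sim\|\nabla f\|_p .
\end{equation}
A third description involves no derivative. By results of Calder\'on and Haj\l asz (\cite{Cal,Haj}), $\nabla f\in L^p$ if and only if
\begin{equation}\label{haj}
|f(x)-f(y)|\le \rho(x,y)\,\big(G(x)+G(y)\big)
\end{equation}
for some $G\in L^p$, where $\rho$ is the distance. When $p=1$, this condition defines the Hardy-Sobolev space (\cite{KS}). Inequality \eqref{haj} is a statement of Lusin type: outside the set $\{G>\lambda\}$, $f$ agrees with a $2\lambda$-Lipschitz function.

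Several properties of the square root are usually read off from \eqref{eucl}. For instance, its domain is preserved by truncations, and its bounded elements form an algebra. If $-\Delta$ is replaced by a uniformly elliptic operator $-\mathrm{div}(a\nabla)$ with real symmetric measurable coefficients, \eqref{eucl} remains true for $1<p\le2$, but it may fail for any given $p>2$ (\cite{AT}).

\subsection{The case of Riemannian manifolds and graphs}
Let $L\ge0$ be the Laplacian of a complete Riemannian manifold or of a weighted graph, and let $d$ be the differential. The equivalence \eqref{eucl} splits into the Riesz inequality and its reverse:
\begin{equation}\label{R}\tag{$R_p$}
\|df\|_p\lesssim\|L^{1/2}f\|_p,
\end{equation}
\begin{equation}\label{RR}\tag{$RR_p$}
\|L^{1/2}f\|_p\lesssim\|df\|_p .
\end{equation}
Coulhon and Duong conjectured in \cite{CD} that $(R_p)$ always holds for $1<p\le2$. This was recently proved by Chen, Jiang, Li and Li (\cite{CJLL}, see \cite{Wang} for graphs), by means of an obstacle problem introduced in this context by Ouyang, Spector and Stockdale (\cite{OSS}). By duality, $(RR_p)$ always holds for $p\ge2$.

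For $1<p<2$, the space defined by $L^{1/2}$ is therefore contained in the space defined by the gradient. It can be strictly smaller, as on the Vicsek graph (\cite{CCFR}). Two questions remain: what is this space, and when do the two spaces coincide?

The known answers depend on geometric assumptions. Auscher and Coulhon (\cite{AC}) proved $(RR_p)$ for $q<p\le2$ on doubling manifolds with an $L^q$ Poincar\'e inequality, and Badr and Russ (\cite{BR}) treated graphs. On doubling graphs with a Poincar\'e inequality, Russ and Turkawi (\cite{RT}) characterized Sobolev and Hardy-Sobolev spaces by \eqref{haj}, by maximal functions and by atoms supported in balls. Manifolds with ends, gluing and curvature conditions are considered in \cite{DR,He2,He3}. The algebra property was studied in \cite{CRT,BBR,BCF} under assumptions on the volume growth and the heat kernel.

\medskip

In this paper we answer both questions with no geometric assumption. The idea is to keep the Lusin form of \eqref{haj}, but to measure the approximating function by its energy rather than by its Lipschitz constant. The resulting quantity involves neither a distance nor a semigroup, and it turns out to be equivalent to $\|L^{1/2}f\|_p$ for $1<p<2$. The main consequences are the following.
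\begin{itemize}
\item For $1<p\le 2$, the square root is monotone in $L^p$. In particular its domain does not change when the Dirichlet form is replaced by an equivalent one (Theorem \ref{compar}).
\item The chain rule and the algebra property hold in $L^p$, $1<p\le2$, for every symmetric Markov semigroup (Theorem \ref{algebra}).
\item For $1<p<2$, $(RR_p)$ is equivalent to a Lusin property, and it implies $(RR_r)$ for all $r$ near $p$ (Theorem \ref{reverse}). This is an analogue, without doubling, of the theorem of Keith and Zhong (\cite{KZ}) on Poincar\'e inequalities.
\item $(RR_p)$ is invariant under quasi-isometries (Theorem \ref{stable}).
\end{itemize}

Three ingredients are borrowed. The obstacle decomposition (Lemma \ref{obstacle}) comes from \cite{OSS,CJLL}. It gives one half of the characterization. Averaging truncations over many levels, as we do in Section \ref{secopen}, is an idea of \cite{KZ}. Our functional is a real interpolation functional with $L^0$ as an endpoint, in the sense of \cite{PS}. The other half of the characterization rests on Lemma \ref{atom}, which shows that a function of finite energy supported in an arbitrary set of finite measure behaves like a Hardy-Sobolev atom.

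\section{Description of the results}
\subsection{Presentation of the setting}
All functions are real-valued.

\subsubsection{Graphs}
Let $\Gamma$ be a countable set and let $\mu_{xy}=\mu_{yx}\ge0$ be a weight such that $m(x):=\sum_y\mu_{xy}\in(0,\infty)$ for all $x$. The edges are the pairs $(x,y)$ with $\mu_{xy}>0$. Put $p(x,y)=\mu_{xy}/m(x)$, $Pf(x)=\sum_yp(x,y)f(y)$ and $L=I-P$. The differential is $df(x,y)=f(y)-f(x)$, and the edge $(x,y)$ has measure $\nu(x,y)=\mu_{xy}/2$. The energy of $f\in L^2(\Gamma,m)$ is
$$
\E(f):=\langle Lf,f\rangle=\|df\|_{L^2(\nu)}^2 .
$$
The degrees may be unbounded. When $\Gamma$ is connected, $\rho$ denotes the graph distance.

\subsubsection{Dirichlet spaces}
The proofs use so little of the graph that we work in the following generality. A {\it Dirichlet space} is a $\sigma$-finite measure space $(X,m)$ together with a symmetric Dirichlet form $\E$ on $L^2(X,m)$, with domain $\F$ and generator $L\ge0$. No regularity or locality is required. We set
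$$
A:=L^{1/2},\qquad\mbox{so that}\qquad \F=D(A),\quad \E(f,g)=\langle Af,Ag\rangle,\quad \E(f):=\E(f,f).
$$
We use three standard facts (\cite{BH,FOT}).
\begin{itemize}
\item[$(a)$] If $\varphi$ is $1$-Lipschitz, $\varphi(0)=0$ and $f\in\F$, then $\varphi(f)\in\F$ and $\E(\varphi(f))\le\E(f)$.
\item[$(b)$] If $f,g\in\F$ are bounded, then $fg\in\F$ and $\E(fg)^{1/2}\le\|f\|_\infty\E(g)^{1/2}+\|g\|_\infty\E(f)^{1/2}$.
\item[$(c)$] For $0<\alpha\le1$, $L^\alpha$ is again the generator of a Dirichlet form. In particular, $e^{-tA}$ is positivity preserving and contractive on every $L^p$.
\end{itemize}
We write $m(f\ne g)$ for the measure of $\{f\ne g\}$, and $\F_0:=\{f\in\F;\ m(f\ne0)<\infty\}$.

\subsubsection{The differential}
A {\it differential} is a linear map $d$ from $\F$ to the square integrable sections of a field of Hilbert spaces over a $\sigma$-finite measure space $(Y,\nu)$, such that
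\begin{equation}\label{diff}
\|df\|_2^2=\E(f)\qquad\mbox{and}\qquad \nu(df\ne0)\le m(f\ne0).
\end{equation}
The differential of a graph satisfies \eqref{diff}. So does the usual gradient on a weighted Riemannian manifold, on an open subset with Dirichlet or Neumann conditions, or on the Wiener space. Every statement which involves $d$ assumes that a differential is given.

We require $(R_p)$ for all $f\in\F$, and $(RR_p)$, $1<p<2$, for all $f\in\F_0$. By density, it is equivalent to require $(RR_p)$ for finitely supported functions on a graph, or for $C_c^\infty$ functions on a complete manifold.

\subsection{Characterizations of Sobolev spaces}
\begin{defi}
For $f\in\F$, $\lambda>0$ and $1\le p<2$, set
$$
J_\lambda(f):=\inf_{g\in\F}\Big\{\E(g)+\lambda^2\,m(f\ne g)\Big\},\qquad
[f]_p:=\Big(\int_0^\infty\lambda^{p-3}J_\lambda(f)\,d\lambda\Big)^{1/p}.
$$
\end{defi}

\begin{theo}\label{main}
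There are absolute constants $c,C>0$ such that, on every Dirichlet space, for all $1<p<2$ and all $f\in\F$,
$$
c\,\|L^{1/2}f\|_p^p\le(2-p)\,[f]_p^p\le\frac{C}{p-1}\,\|L^{1/2}f\|_p^p .
$$
\end{theo}

For $p>2$ there is a dual description. For $s>0$, put
$$
\beta_f(s):=\sup\big\{|\E(f,w)|;\ w\in\F,\ m(w\ne0)\le s,\ \E(w)\le1/s\big\}.
$$
On a graph, $s\beta_f(s)^2$ is the supremum of the energy that can be saved by replacing $f$ with its harmonic extension inside a finite set of measure at most $s$.

\begin{theo}\label{large}
On every Dirichlet space, for all $2<p<\infty$ and all $f\in\F$,
$$
\|L^{1/2}f\|_p^p\sim\int_0^\infty\beta_f(s)^p\,ds,
$$
with constants depending only on $p$.
\end{theo}

\subsection{Hardy-Sobolev spaces}
The functional $[\,\cdot\,]_1$ plays the role of a Hardy-Sobolev norm. Call $w\in\F_0$ an {\it atom} if $m(w\ne0)\,\E(w)\le1$. Its support is arbitrary and no cancellation is required. On a connected graph, let $\|f\|_{\dot M^{1,p}}$ be the infimum of $\|G\|_p$ over all $G\geq 0$ satisfying \eqref{haj}.

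\begin{theo}\label{hardy}
\begin{itemize}
\item[$1.$] On every Dirichlet space, $\|L^{1/2}f\|_1\lesssim[f]_1$. If $[f]_1<\infty$, then $df=\sum_jc_j\,da_j$ in $L^1$, where the $a_j$ are atoms and $\sum_j|c_j|\lesssim[f]_1$.
\item[$2.$] On every connected graph, $[f]_p\lesssim\|f\|_{\dot M^{1,p}}$ for $1\le p<2$ and finitely supported $f$.
\item[$3.$] Assume that $\Gamma$ satisfies the hypotheses of \cite{RT} for $p=1$: it is infinite, connected and doubling, it satisfies the scaled $L^1$ Poincar\'e inequality on balls, every vertex carries a loop, and $p(x,y)$ is bounded below on edges. Then $[f]_1\sim\|f\|_{\dot M^{1,1}}$ for finitely supported $f$.
\end{itemize}
\end{theo}

Thus $[\,\cdot\,]_1$ extends the Hardy-Sobolev norm of \cite{RT} to all graphs.

\subsection{Comparison of square roots and Sobolev algebras}
By the L\"owner-Heinz inequality, $L'\le L$ implies $L'^\alpha\le L^\alpha$ for $0<\alpha\le1$. For Markov generators, this monotonicity extends to $L^p$.

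\begin{theo}\label{compar}
Let $(X,m,\E,\F)$ and $(X,m',\E',\F')$ be Dirichlet spaces on the same measurable space, with generators $L$ and $L'$. Assume that $m'\le Km$, that $\F\subset\F'$, and that $\E'(f)\le K\E(f)$ for all $f\in\F$. Then, for all $1<p\le2$, $0<\alpha\le1$ and $f\in D(L^{\alpha/2})$,
$$
\|L'^{\alpha/2}f\|_{L^p(m')}^p\le\frac{CK}{p-1}\,\|L^{\alpha/2}f\|_{L^p(m)}^p ,
$$
where $C$ is an absolute constant.
\end{theo}

For example, $\|L^{1/2}f\|_p$ changes by at most a bounded factor under a bi-Lipschitz change of a Riemannian metric, or under a bounded change of the weights of a graph. Combined with the dimension-free inequalities of Stein and Meyer (\cite{Ste,Mey}), Theorem \ref{compar} gives $\|L^{1/2}f\|_p\sim\|\nabla f\|_p$, $1<p\le2$, for uniformly elliptic real symmetric measurable coefficients on $\R^n$ and on the Wiener space. The constants depend only on $p$ and the ellipticity. The examples of \cite{AT} show that the theorem fails for every $p>2$.

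\begin{theo}\label{algebra}
On every Dirichlet space, let $1<p\le2$, $0<\alpha\le1$ and $f,g\in D(L^{\alpha/2})$. If $\varphi$ is $1$-Lipschitz and $\varphi(0)=0$, then
$$
\|L^{\alpha/2}\varphi(f)\|_p\le\frac C{p-1}\|L^{\alpha/2}f\|_p .
$$
If $f$ and $g$ are bounded, then
$$
\|L^{\alpha/2}(fg)\|_p\le\frac C{p-1}\Big(\|g\|_\infty\|L^{\alpha/2}f\|_p+\|f\|_\infty\|L^{\alpha/2}g\|_p\Big).
$$
Here $C$ is absolute. The bounded functions in the $L^p$ domain of $L^{\alpha/2}$ form an algebra.
\end{theo}

For $\alpha<1$, the algebra property in this range of $p$ was proved in \cite{BCF} under doubling and Gaussian upper bounds. For $p>2$ it can fail (\cite{CR}).

\subsection{Riesz transforms}
Our main result on the reverse inequality is the following.

\begin{theo}\label{reverse}
Let $1<p<2$. On every Dirichlet space with a differential, the following are equivalent.
\begin{itemize}
\item[$1.$] $(RR_p)$ holds.
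\item[$2.$] $\|L^{1/2}f\|_{p,\infty}\lesssim\|df\|_p$ for all $f\in\F_0$.
\item[$3.$] There is $K>0$ such that, for all $f\in\F_0$ and $\lambda>0$, some $g\in\F$ satisfies
\begin{equation}\label{lusin}
m(f\ne g)\le K\lambda^{-p}\|df\|_p^p\qquad\mbox{and}\qquad\|dg\|_2^2\le K\lambda^{2-p}\|df\|_p^p .
\end{equation}
\item[$4.$] There is $\epsilon>0$ such that $(RR_r)$ holds whenever $|r-p|<\epsilon$.
\end{itemize}
In $4$, $\epsilon$ and the constants depend only on $p$ and $K$.
\end{theo}

Condition $3$ does not mention the operator $L$, so it is easily transported from one space to another.

\begin{theo}\label{stable}
Let $1<p<2$.
\begin{itemize}
\item[$1.$] $(RR_p)$ is preserved by a bi-Lipschitz change of the metric of a Riemannian manifold, and by a change of the weights of a graph by factors bounded above and below.
\item[$2.$] Let $\Gamma,\Gamma'$ be connected graphs whose transition probabilities are bounded below on edges. Let $\Phi:\Gamma\to\Gamma'$ be a quasi-isometry such that $m'(\Phi(x))\sim m(x)$. Then $(RR_p)$ holds on $\Gamma$ if and only if it holds on $\Gamma'$.
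\end{itemize}
\end{theo}

In particular, for Cayley graphs, $(RR_p)$ depends only on the quasi-isometry class of the group. Next, openness is the only general restriction on the set of exponents.

\begin{theo}\label{range}
For every open set $U\subset(1,2)$ there is a graph of degree $2$, in general not connected, such that $\{p\in(1,2);\ (RR_p)\mbox{ holds}\}=U$.
\end{theo}

Finally, the comparison theorem has a consequence for $p>2$. Let $a$ be a measurable field of symmetric operators over $Y$ with $\kappa^{-1}\le a\le\kappa$, and let $m_a$ be a measure with $m_a\sim m$. Assume that $\E_a(f):=\langle a\,df,df\rangle$ is a Dirichlet form on $L^2(m_a)$, and let $L_a$ be its generator. This covers both situations in item $1$ of Theorem \ref{stable}.

\begin{theo}\label{meyers}
Assume that $L$ satisfies $(R_p)$ for some $p>2$. Then every such $L_a$ satisfies $(R_r)$ for some $r>2$. If $\|a-I\|_\infty$ is small enough, $L_a$ satisfies $(R_p)$.
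\end{theo}

The validity of $(R_r)$ for some $r>2$ is thus a bi-Lipschitz invariant of an arbitrary manifold. In \cite{AC} it was derived from doubling and the $L^2$ Poincar\'e inequality.

\section{A Calder\'on-Zygmund decomposition without balls}
For a measurable function $h$, set
$$
H_\lambda(h):=\int_X\min\big(|h|^2,\lambda|h|\big)\,dm .
$$
This functional is continuous on $L^2$. Direct computations give
\begin{equation}\label{Hsum}
H_\lambda(h)\le4\|h_1\|_2^2+2\lambda\|h_2\|_1\qquad\mbox{whenever }|h|\le|h_1|+|h_2|,
\end{equation}
\begin{equation}\label{Hint}
\int_0^\infty\lambda^{p-3}H_\lambda(h)\,d\lambda=\frac{\|h\|_p^p}{(p-1)(2-p)}\qquad(1<p<2).
\end{equation}
From the definition of $J_\lambda$,
\begin{equation}\label{Jprop}
J_\lambda\le J_{2\lambda}\le4J_\lambda,\qquad J_\lambda(f)\le\min\big(\E(f),\lambda^2m(f\ne0)\big),\qquad J_\lambda(f+g)\le2J_\lambda(f)+2J_\lambda(g).
\end{equation}
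In particular, $[f]_p^p\sim\sum_{j\in\Z}2^{j(p-2)}J_{2^j}(f)$. In this section we compare $J_\lambda(f)$ with $H_\lambda(Af)$.

\subsection{The obstacle problem}
The next lemma is a version of the decomposition of \cite{OSS,CJLL}. We include a proof.

\begin{lem}\label{obstacle}
Let $h\in L^1\cap L^2$ and $\lambda,\epsilon>0$. There exist $u\in\F$ and $b\in L^1\cap L^\infty$ such that
$$
h=(A+\epsilon)u+b,\qquad|b|\le\lambda,\qquad\|b\|_1\le\|h\|_1,\qquad m(u\ne0)\le\|h\|_1/\lambda .
$$
\end{lem}
{\bf Proof: } put $B=A+\epsilon$ and $S_n(t)=\mathrm{sgn}(t)(|t|-\lambda/n)_+$. By $(c)$, $(B+n)^{-1}$ has norm at most $(n+\epsilon)^{-1}$ on $L^1$ and on $L^2$. Hence $u\mapsto(B+n)^{-1}(h+nS_n(u))$ is a strict contraction of $L^1\cap L^2$. Let $u_n\in\F$ be its fixed point, and set $v_n=S_n(u_n)$ and $b_n=n(u_n-v_n)$. Then
$$
Bu_n+b_n=h,\qquad|b_n|\le\lambda,\qquad b_nv_n=\lambda|v_n|,\qquad n|u_n|=n|v_n|+|b_n| .
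$$
The fixed point equation gives $n\|u_n\|_1\le\|h\|_1+n\|v_n\|_1$, so that $\|b_n\|_1\le\|h\|_1$. It follows that $\|b_n\|_2^2\le\lambda\|h\|_1$ and $m(v_n\ne0)\le\|h\|_1/\lambda$.

Since $b_kv_n\le\lambda|v_n|=b_nv_n$, we have $(b_n-b_k)(v_n-v_k)\ge0$. Therefore
$$
\epsilon\|u_n-u_k\|_2^2\le\langle B(u_n-u_k),u_n-u_k\rangle\le-\Big\langle b_n-b_k,\frac{b_n}n-\frac{b_k}k\Big\rangle\longrightarrow0
$$
as $n,k\to\infty$. Thus $u_n$ and $v_n$ converge in $L^2$ to the same limit $u$. Along a subsequence, $v_n\to u$ almost everywhere and $b_n\to b$ weakly in $L^2$. The graph of $B$ is weakly closed, so $u\in\F$ and $Bu+b=h$. The bounds on $b$ pass to the weak limit, and Fatou's lemma gives the bound on $m(u\ne0)$. \fin

\begin{prop}\label{upper}
For all $f\in\F$ and $\lambda>0$, $J_\lambda(f)\le3H_\lambda(Af)$.
\end{prop}
{\bf Proof: } let $h=(A+\epsilon)f$, $h_0=h\one_{|h|\le\lambda}$ and $h_1=h-h_0\in L^1\cap L^2$. Apply Lemma \ref{obstacle} to $h_1$ and set $g=f-u$. Then $(A+\epsilon)g=h_0+b$, so
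$$
\E(g)\le\|h_0+b\|_2^2\le2\|h_0\|_2^2+2\lambda\|h_1\|_1,\qquad\lambda^2m(f\ne g)\le\lambda\|h_1\|_1 .
$$
Hence $J_\lambda(f)\le3H_\lambda((A+\epsilon)f)$. Let $\epsilon\to0$. \fin

\subsection{The estimate for atoms}
\begin{lem}\label{atom}
For all $w\in\F_0$,
$$
\|Aw\|_1\le2\,m(w\ne0)^{1/2}\,\E(w)^{1/2}.
$$
\end{lem}
{\bf Proof: } let $E=\{w\ne0\}$. The integral of $|Aw|$ over $E$ is at most $m(E)^{1/2}\E(w)^{1/2}$ by the Cauchy-Schwarz inequality. Since $e^{-tA}$ is positive and contractive on $L^1$,
$$
\int_{X\setminus E}|e^{-tA}w|\,dm\le\int_{X\setminus E}e^{-tA}|w|\,dm\le\int_E\big(|w|-e^{-tA}|w|\big)\,dm\le t\,m(E)^{1/2}\big\|A|w|\big\|_2 .
$$
By $(a)$, $\|A|w|\|_2\le\E(w)^{1/2}$. On $X\setminus E$, $Aw$ is the $L^2$ limit of $-t^{-1}e^{-tA}w$ as $t\to0$. Fatou's lemma concludes the proof. \fin

\subsection{The decomposition}\label{decomp}
Fix $f\in\F$ and $\lambda>0$. Write $\lambda_j=2^j\lambda$ and $J_j=J_{\lambda_j}(f)$ for $j\in\Z$. Choose $g_j\in\F$ such that
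\begin{equation}\label{gj}
\E(g_j)+\lambda_j^2\,m(f\ne g_j)\le2J_j .
\end{equation}
This is clearly possible if $J_j>0$. If $J_j=0$, take a minimizing sequence $(g^n)$. Then $Ag^n\to0$ in $L^2$, and $A(f-g^n)\to0$ in $L^1$ by Lemma \ref{atom}. So $Af=0$, and $g_j=f$ works.

Set $w_j=g_{j+1}-g_j$. By \eqref{Jprop} and \eqref{gj},
\begin{equation}\label{wj}
m(w_j\ne0)\le4\lambda_j^{-2}J_j,\qquad\E(w_j)\le20J_j .
\end{equation}
Moreover,
\begin{equation}\label{ends}
\lim_{j\to-\infty}\E(g_j)=0,\qquad\E(f-g_j)\le6\E(f),\qquad\lim_{j\to+\infty}m(f\ne g_j)=0 .
\end{equation}
The first assertion follows from Proposition \ref{upper} and dominated convergence. The other two follow from $J_j\le\E(f)$.

\begin{prop}\label{lower}
Let $T$ be a sublinear operator from $\F$ to measurable functions on $X$ such that
$$
\|Tg\|_2\le\E(g)^{1/2}\quad(g\in\F),\qquad\|Tw\|_1\le2\,m(w\ne0)^{1/2}\E(w)^{1/2}\quad(w\in\F_0).
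$$
Then, for all $f\in\F$ and $\lambda>0$,
$$
H_\lambda(Tf)\le44\sum_{j\ge0}2^{-j}J_{2^j\lambda}(f)\qquad\mbox{and}\qquad\|Tf\|_1\lesssim[f]_1 .
$$
\end{prop}
{\bf Proof: } for all $n\ge1$,
$$
|Tf|\le|Tg_0|+\sum_{0\le j<n}|Tw_j|+|T(f-g_n)| .
$$
We have $\|Tg_0\|_2^2\le2J_0$. By \eqref{wj}, $\|Tw_j\|_1\le18J_j/\lambda_j$. By \eqref{ends}, $\|T(f-g_n)\|_1\to0$. The first inequality now follows from \eqref{Hsum}.

Dividing it by $\lambda$ gives $\lambda^{-1}H_\lambda(Tf)\le44\sum_{j\ge0}J_j/\lambda_j\lesssim[f]_1$. The left-hand side increases to $\|Tf\|_1$ as $\lambda\to0$. \fin

By Lemma \ref{atom}, Proposition \ref{lower} applies to $T=A$.

\section{Proofs of the characterizations of Sobolev and Hardy-Sobolev spaces}
\subsection{The case $1<p<2$}
{\bf Proof of Theorem \ref{main}: } multiply the inequalities of Propositions \ref{upper} and \ref{lower} by $\lambda^{p-3}$ and integrate. By \eqref{Hint},
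$$
\frac13\,[f]_p^p\le\frac{\|Af\|_p^p}{(p-1)(2-p)}\le44\sum_{j\ge0}2^{-j(p-1)}\,[f]_p^p\le\frac{88}{p-1}\,[f]_p^p .
$$
This is the desired conclusion. \fin

\begin{rem}\label{cjll}
For every $g\in\F$, the set $\{|df|>\lambda\}$ is contained in $\{dg\ne df\}\cup\{|dg|>\lambda\}$. By \eqref{diff}, $\lambda^2\nu(|df|>\lambda)\le J_\lambda(f)$, so that $\|df\|_p^p\le p[f]_p^p$. Theorem \ref{main} therefore contains the inequality $(R_p)$, $1<p<2$, of \cite{CJLL}.
\end{rem}

\subsection{The case $p>2$}
{\bf Proof of Theorem \ref{large}: } let $h=Af$ and let $h^*$ be the nonincreasing rearrangement of $|h|$. If $w$ is admissible in the definition of $\beta_f(s)$, then $\|Aw\|_2\le s^{-1/2}$, and $\|Aw\|_1\le2$ by Lemma \ref{atom}. Splitting $h$ at the height $h^*(s)$, we obtain
$$
\beta_f(s)\le2h^*(s)+s^{-1/2}\big\|(|h|-h^*(s))_+\big\|_2\le3\Big(\frac1s\int_0^sh^*(t)^2dt\Big)^{1/2}.
$$
Hardy's inequality in $L^{p/2}$ gives $\int_0^\infty\beta_f^p\lesssim\|h\|_p^p$.

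Conversely, let $v\in\F$ with $Av\in L^{p'}$. Apply Section \ref{decomp} to $v$, with $\lambda=1$. By \eqref{ends} and Lemma \ref{atom}, $A(v-g_j)$ is bounded in $L^2$ and tends to $0$ in $L^1$ as $j\to+\infty$, so it tends to $0$ weakly in $L^2$. Hence $\E(f,v)=\sum_j\E(f,w_j)$. Put
$$
s_j=4^{1-j}J_{2^j}(v),\qquad\sigma_j=\sum_{l\ge j}2^{l-j}s_l .
$$
Then $\sigma_j\ge s_j$ and $\sigma_j\ge2\sigma_{j+1}$. Since $1<p'<2$, Theorem \ref{main} yields
$$
\sum_j2^{jp'}\sigma_j\lesssim\sum_l2^{lp'}s_l\lesssim\|Av\|_{p'}^{p'} .
$$
By \eqref{wj}, $m(w_j\ne0)\le\sigma_j$ and $\E(w_j)\le5\cdot4^j\sigma_j$. Therefore $|\E(f,w_j)|\le3\cdot2^j\sigma_j\beta_f(\sigma_j)$, where we omit the indices with $\sigma_j=0$, for which $w_j=0$. The function $s^{1/2}\beta_f(s)$ is nondecreasing and the intervals $[\sigma_j,2\sigma_j)$ are disjoint. So $\sum_j\sigma_j\beta_f(\sigma_j)^p\lesssim\int_0^\infty\beta_f^p$, and H\"older's inequality gives
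$$
|\langle Af,Av\rangle|\lesssim\Big(\int_0^\infty\beta_f^p\Big)^{1/p}\|Av\|_{p'} .
$$
Now take $\phi\in L^2\cap L^{p'}$ and $v=(A+\epsilon)^{-1}\phi$. Then $\|Av\|_{p'}\le2\|\phi\|_{p'}$, and $\langle Af,Av\rangle\to\langle Af,\phi\rangle$ as $\epsilon\to0$ by the spectral theorem. We conclude by duality. \fin

\subsection{The case $p=1$}
{\bf Proof of Theorem \ref{hardy}: } the first inequality in item $1$ is part of Proposition \ref{lower}. Take $\lambda=1$ in Section \ref{decomp} and write $w_j=c_ja_j$, where $c_j=9\cdot2^{-j}J_j$. By \eqref{wj}, $a_j$ is an atom, and $\sum_j c_j\lesssim[f]_1$. By \eqref{diff}, $\|da_j\|_1\le1$, so $\sum_j dw_j$ converges in $L^1$. Its sum is $df$: by \eqref{ends}, $dg_j\to0$ in $L^2$ as $j\to-\infty$, and $d(f-g_j)\to0$ in $L^1$ as $j\to+\infty$.

For item $2$, let $G\in L^p$ satisfy \eqref{haj}. Then $\|df\|_p\le2\|G\|_p$. The restriction of $f$ to $\{G\le\lambda\}$ has a $2\lambda$-Lipschitz extension $g$ to $\Gamma$ with $|g|\le\|f\|_\infty$. This function belongs to $L^2$. Outside a set of edges of measure at most $m(G>\lambda)$, we have $dg=df$. Hence
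$$
J_\lambda(f)\le\int\min(|df|,2\lambda)^2d\nu+5\lambda^2m(G>\lambda).
$$
Integrating against $\lambda^{p-3}d\lambda$ gives $[f]_p\lesssim\|G\|_p$.

For item $3$, let $f_B$ denote the mean of $f$ over a closed ball $B$ of radius $r(B)$, and let
$$
Nf(x)=\sup_{B\ni x}\frac1{r(B)m(B)}\int_B|f-f_B|\,dm .
$$
Under our hypotheses, it is proved in \cite{RT} that $|f(x)-f_{B(x,r)}|\lesssim rNf(x)$, that a multiple of $Nf$ satisfies \eqref{haj}, and that
$$
\|Nf\|_2\lesssim\E(f)^{1/2},\qquad\|Nf\|_1\sim\|f\|_{\dot M^{1,1}} .
$$
It suffices to check that a multiple of $N$ satisfies the second assumption of Proposition \ref{lower}.

Let $w\in\F_0$ and $E=\{w\ne0\}$. Let $E^*\supset E$ be the union of the balls $B$ such that $m(B\cap E)>m(B)/2$. By the maximal inequality, $m(E^*)\lesssim m(E)$. Let $x\in E$ and $y\notin E^*$, and put $B=B(x,\rho(x,y))$. Then $w$ vanishes on at least half of $B$, so $|w_B|\le2\rho(x,y)Nw(x)$. Consequently $|w(x)-w(y)|=|w(x)|\lesssim\rho(x,y)Nw(x)$. It follows that a multiple of $\one_{E^*}Nw$ satisfies \eqref{haj} for $w$. Thus
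$$
\|Nw\|_1\lesssim\|\one_{E^*}Nw\|_1\lesssim m(E)^{1/2}\|Nw\|_2\lesssim m(E)^{1/2}\E(w)^{1/2},
$$
as required. \fin

\section{Proofs of the comparison and algebra properties}
{\bf Proof of Theorem \ref{compar}: } let first $\alpha=1$. The case $p=2$ is the hypothesis. Every competitor for $J_\lambda(f)$ is a competitor for the functional $J'_\lambda(f)$ of the second space. So $J'_\lambda(f)\le KJ_\lambda(f)$. For $p<2$, apply Theorem \ref{main} in both spaces. The factors $2-p$ cancel, and the result follows.

For $0<\alpha<1$, the spectral theorem gives
$$
\|L^{\alpha/2}f\|_2^2=\frac{\sin\pi\alpha}\pi\int_0^\infty\inf_{g\in\F}\Big\{\|f-g\|_2^2+t\,\E(g)\Big\}\,\frac{dt}{t^{1+\alpha}} .
$$
Hence the Dirichlet forms generated by $L^\alpha$ and $L'^\alpha$ satisfy the hypotheses of the theorem with the same $K$, and the first case applies to them. \fin

\noindent{\bf Proof of Theorem \ref{algebra}: } by $(c)$, we may assume that $\alpha=1$. For $p=2$ the two inequalities are $(a)$ and $(b)$. Let $p<2$.

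If $f_1$ is a competitor for $J_\lambda(f)$, then $\varphi(f_1)$ agrees with $\varphi(f)$ wherever $f_1=f$. By $(a)$, $J_\lambda(\varphi(f))\le J_\lambda(f)$.

For the product, assume by homogeneity that $\|f\|_\infty=\|g\|_\infty=1$. Let $f_1$ and $g_1$ be competitors for $J_\lambda(f)$ and $J_\lambda(g)$. By $(a)$, truncating them to $[-1,1]$ does not increase their cost. Using $f_1g_1$ and $(b)$, we get $J_\lambda(fg)\le2J_\lambda(f)+2J_\lambda(g)$. Both inequalities now follow from Theorem \ref{main}.

Finally, let $f,g$ be bounded functions in the $L^p$ domain of $A$. They belong to $L^2$, so $f_n=e^{-A/n}f$ and $g_n=e^{-A/n}g$ belong to $\F$. We have $\|f_n\|_\infty\le\|f\|_\infty$ and $\|Af_n\|_p\le\|Af\|_p$, and likewise for $g_n$. Then $f_ng_n\to fg$ in $L^p$, while $A(f_ng_n)$ is bounded in $L^p$. Since $A$ is closed on the reflexive space $L^p$, $fg$ belongs to its domain. \fin

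\section{Reverse Riesz inequalities}
\subsection{Self-improvement}\label{secopen}
We use the following form of real interpolation between $L^1$ and $L^2$.

\begin{lem}\label{interp}
Let $1<p<2$. Let $(D_l)$ be a finite family of functions on $Y$, indexed by integers, such that $\|D_l\|_1\le2^{-l}b_l$ and $\|D_l\|_2^2\le b_l$. Then
$$
\Big\|\sum_l|D_l|\Big\|_p^p\le C_p\sum_l2^{l(p-2)}b_l .
$$
\end{lem}
{\bf Proof: } let $\eta=(2-p)/2$ and $n\in\Z$. By the Chebyshev and Cauchy-Schwarz inequalities,
$$
\nu\Big(\sum_l|D_l|>2^{n+1}\Big)\le4^{-n}\Big(\sum_{l\le n}b_l^{1/2}\Big)^2+2^{-n}\sum_{l>n}2^{-l}b_l
\le C_p4^{-n}\sum_{l\le n}2^{\eta(n-l)}b_l+2^{-n}\sum_{l>n}2^{-l}b_l .
$$
Multiply by $2^{np}$ and sum over $n$. \fin

\noindent{\bf Proof of Theorem \ref{reverse}: } the implications $4\Rightarrow1\Rightarrow2$ are obvious. Since $1<p<2$, we have $H_\lambda(h)\lesssim\lambda^{2-p}\|h\|_{p,\infty}^p$. So $2\Rightarrow3$ by Proposition \ref{upper}.

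Assume $3$, so that
\begin{equation}\label{weakJ}
J_\lambda(v)\le2K\lambda^{2-p}\|dv\|_p^p\qquad(v\in\F_0,\ \lambda>0).
\end{equation}
Fix $f\in\F_0$. Let $g_l$ and $J_l$ be given by Section \ref{decomp} with $\lambda=1$, and set
$$
t_l:=2^{l(p-2)}J_l .
$$
We have to bound $\sum_l2^{l(r-p)}t_l\sim[f]_r^r$ by $\|df\|_r^r$.

\medskip
\noindent{\bf Step 1: $dg_l$ is close to a truncation of $df$.} Define
$$
D_l:=dg_l-\one_{|df|\le2^l}\,df .
$$
This section vanishes outside $Z_l=\{dg_l\ne df\}\cup\{|dg_l|>2^l\}$. By \eqref{diff} and \eqref{gj},
$$
\nu(Z_l)\le m(g_l\ne f)+4^{-l}\E(g_l)\le2\cdot4^{-l}J_l .
$$
On $Z_l$ we have $|D_l|\le|dg_l|+2^l$. Hence $\|D_l\|_2^2\le8J_l$ and $\|D_l\|_1\le4\cdot2^{-l}J_l$. By Lemma \ref{interp}, for every finite set $I\subset\Z$,
\begin{equation}\label{Dl}
\Big\|\sum_{l\in I}|D_l|\Big\|_p^p\le C_p\sum_{l\in I}t_l .
\end{equation}

\noindent{\bf Step 2: averaging over levels.} Let $k\ge1$ and $j\in\Z$. Put $I_-=\{j-2k,\dots,j-k-1\}$ and $I_+=\{j+k+1,\dots,j+2k\}$, and define
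$$
\bar g=\frac1k\sum_{l\in I_-}g_l,\qquad\bar u=\frac1k\sum_{l\in I_+}(f-g_l),\qquad v=f-\bar g-\bar u=\frac1k\Big(\sum_{l\in I_+}g_l-\sum_{l\in I_-}g_l\Big).
$$
Then $v\in\F_0$, since each $g_l$ agrees with $f$ outside a set of finite measure. By the definition of $J_\lambda$,
$$
J_{2^j}(f)\le2J_{2^j}(v)+2\E(\bar g)+4^jm(\bar u\ne0).
$$
We multiply this by $2^{j(p-2)}$ and estimate the three terms. By \eqref{gj},
$$
2^{j(p-2)}\E(\bar g)\le2\cdot2^{-k(2-p)}\sum_{l\in I_-}t_l,\qquad2^{jp}\,m(\bar u\ne0)\le2\cdot2^{-kp}\sum_{l\in I_+}t_l .
$$
Let $Y_j=\{2^{j-2k}<|df|\le2^{j+2k}\}$. The sets $I_+$ and $I_-$ have the same cardinality, so the truncations of $df$ cancel outside $Y_j$:
$$
|dv|\le\one_{Y_j}|df|+\frac1k\sum_{l\in I_-\cup I_+}|D_l| .
$$
Using \eqref{weakJ} and \eqref{Dl}, we arrive at
\begin{equation}\label{recursion}
t_j\le8K\int_{Y_j}|df|^pd\nu+\delta_k\sum_{|l-j|\le2k}t_l,\qquad\delta_k:=C_pKk^{-p}+4\cdot2^{-k(2-p)}+2\cdot2^{-kp}.
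\end{equation}

\noindent{\bf Step 3: absorption.} Since $1<p<2$, $k\delta_k\to0$ as $k\to\infty$. Fix $k$, depending only on $p$ and $K$, such that $(4k+1)\delta_k\le1/4$ and $1/k<\min(p-1,2-p)$. Let $|r-p|\le1/(2k)$ and
$$
S:=\sum_j2^{j(r-p)}t_j=\sum_j2^{j(r-2)}J_j .
$$
This sum is finite by \eqref{Jprop}, because $f\in\F_0$ and $0<r<2$. If $|l-j|\le2k$, then $2^{j(r-p)}\le2\cdot2^{l(r-p)}$. On $Y_j$, $2^{j(r-p)}\le2|df|^{r-p}$. Each point of $Y$ lies in at most $4k$ of the sets $Y_j$. Multiplying \eqref{recursion} by $2^{j(r-p)}$ and summing, we get
$$
S\le64Kk\,\|df\|_r^r+\frac12S .
$$
Hence $[f]_r\lesssim\|df\|_r$, and $(RR_r)$ follows from Theorem \ref{main}. \fin

\subsection{Invariance under quasi-isometries}
{\bf Proof of Theorem \ref{stable}: } in item $1$, the space $\F$ is unchanged, while $m$, $\E$ and $\|df\|_p$ change by bounded factors. So \eqref{lusin} is preserved.

In item $2$, the degrees are bounded, and $\mu_{xy}\sim m(x)\sim m(y)$ on edges. Let $\Psi:\Gamma'\to\Gamma$ be a quasi-inverse of $\Phi$. Both maps have fibres of bounded cardinality and send neighbours to points at bounded distance. They also preserve the weights of vertices up to bounded factors. Summing along paths of bounded length, we obtain, for $1\le q\le2$,
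$$
\|f\circ\Psi\|_q\lesssim\|f\|_q,\qquad m'(f\circ\Psi\ne0)\lesssim m(f\ne0),\qquad\|d(f\circ\Psi)\|_q\lesssim\|df\|_q,
$$
the same estimates for $\Phi$, and
$$
\|f-f\circ\Psi\circ\Phi\|_q\lesssim\|df\|_q .
$$
Assume $(RR_p)$ on $\Gamma'$. Let $f\in\F_0$ on $\Gamma$, $f'=f\circ\Psi$ and $e=f-f'\circ\Phi$. Composing competitors with $\Phi$ and using \eqref{lusin} on $\Gamma'$ gives
$$
J_\lambda(f'\circ\Phi)\lesssim J'_\lambda(f')\lesssim\lambda^{2-p}\|df\|_p^p .
$$
Since $\E(g)\le2\|g\|_2^2$ on a graph, the competitor $e\one_{|e|\le\lambda}$ shows that
$$
J_\lambda(e)\le2\lambda^{2-p}\|e\|_p^p\lesssim\lambda^{2-p}\|df\|_p^p .
$$
By \eqref{Jprop}, \eqref{lusin} holds on $\Gamma$. The converse follows by symmetry. \fin

\subsection{The set of admissible exponents}
For $1\le\gamma<2$, let $\Gamma_\gamma$ be $\Z$ with the weights $\mu_{n,n+1}=\mu_{-n,-n-1}=(n+1)^{\gamma-1}$, $n\ge0$. This is a discrete version of the broken line, on which the reverse inequality was studied by He (\cite{He1}).

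\begin{lem}\label{line}
Let $1<p<2$. If $p\ne\gamma$, then \eqref{lusin} holds on $\Gamma_\gamma$, with $K$ depending only on $p$ and on a lower bound for $|p-\gamma|$. If $p=\gamma$, it fails.
\end{lem}
{\bf Proof: } let $p\ne\gamma$. The elements of $\F_0$ are finitely supported. By homogeneity, assume that $\|df\|_p=1$, so that $|df|\le1$. If $\lambda>1$, take $g=f$. Otherwise let $n_0\geq 1$ be the power of $2$ such that $n_0\le\lambda^{-p/\gamma}<2n_0$.

On $[-n_0,n_0]$, let $g$ be the affine function which agrees with $f$ at the endpoints. H\"older's inequality gives
$$
|f(n_0)-f(-n_0)|\lesssim n_0^{1-\gamma/p}\lesssim\lambda n_0 .
$$
Here one sums $|df|$ over $[-n_0,n_0]$ if $p>\gamma$, and over the complement of this interval if $p<\gamma$. So this interval has measure $\lesssim\lambda^{-p}$, and contributes $\lesssim\lambda^{2-p}$ to $\E(g)$.

On each block $I=\pm[2^in_0,2^{i+1}n_0]$, $i\ge0$, the weights are comparable to a constant. By H\"older's inequality, the unweighted mean of $|df|$ over $I$ is at most $C_0\lambda$. Select the maximal dyadic subintervals of $I$ on which this mean exceeds $C_0\lambda$. Let $g$ be the affine interpolant of $f$ on each of them, and let $g=f$ elsewhere in $I$. Then
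$$
|dg|\le2C_0\lambda\ \mbox{ on }I,\qquad\int_I|dg|^pd\nu\lesssim\int_I|df|^pd\nu,\qquad m(I\cap\{f\ne g\})\lesssim\lambda^{-p}\int_I|df|^pd\nu .
$$
Summing over the blocks gives \eqref{lusin}.

Now let $p=\gamma$ and $M\ge4$. Set $f(n)=0$ for $n\le0$, and
$$
f(n)=\frac{\min\big(\log n,\log(M^2/n)\big)_+}{\log M}\qquad(n\ge1).
$$
Then $\|df\|_p^p\lesssim(\log M)^{1-p}$, and $f\ge1/2$ on $[M,2M]$. Let $g\in\F$. If $g$ differs from $f$ everywhere on $[M,2M]$, or everywhere on $[-2M,-M]$, then $m(f\ne g)\gtrsim M^p$. Otherwise $g$ varies by at least $1/2$ on $[-2M,2M]$, and the Cauchy-Schwarz inequality gives $\E(g)\gtrsim M^{p-2}$. So $J_\lambda(f)\gtrsim\lambda^{2-p}$ for $\lambda=1/M$. As $M\to\infty$, this contradicts \eqref{lusin}. \fin

\noindent{\bf Proof of Theorem \ref{range}: } if $U=(1,2)$, take $\Gamma_1$. Otherwise, let $F_0$ be a finite or countable dense subset of $F=(1,2)\setminus U$, and let $\Gamma$ be the disjoint union of the graphs $\Gamma_\gamma$, $\gamma\in F_0$. A point $p\in U$ is at positive distance from $F_0$. By Lemma \ref{line}, \eqref{lusin} then holds uniformly on the components, hence on $\Gamma$. For $p\in F_0$, \eqref{lusin} fails. By Theorem \ref{reverse}, the set of admissible exponents is open, so $(RR_p)$ fails for all $p\in F$. \fin

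\section{Boundedness of Riesz transforms for $p>2$}
We combine Theorem \ref{compar} with two known devices: the Neumann series of Meyers (\cite{Meyers}), and the reduction of $(R_p)$ to the Hodge projector and a reverse inequality (\cite{AC}).

\medskip
\noindent{\bf Proof of Theorem \ref{meyers}: } let $\mathcal R$ be the partial isometry on $L^2$ which vanishes on $\ker A$ and satisfies $\mathcal RAf=df$ for $f\in\F$. Then $\Pi=\mathcal R\mathcal R^*$ is the orthogonal projection onto the closure of $d\F$. For $h\in L^2\cap L^q$, the functions $v_\epsilon=(A+\epsilon)^{-1}h$ satisfy
\begin{equation}\label{approx}
\|Av_\epsilon\|_q\le2\|h\|_q,\qquad dv_\epsilon\to\mathcal Rh\ \mbox{ in }L^2\mbox{ as }\epsilon\to0 .
\end{equation}
Thus $(R_q)$ implies that $\mathcal R$ is bounded on $L^q$. By the hypothesis, Remark \ref{cjll} and interpolation, $\mathcal R$ is bounded on $L^q$ for $p'\le q\le p$. So is $\Pi$, and by the Riesz-Thorin theorem $\limsup_{q\to2}\|\Pi\|_{q\to q}\le1$.

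Suppose that $2<r\le p$ and
\begin{equation}\label{small}
\|I-a\|_\infty\,\|\Pi\|_{r'\to r'}<1,\qquad\|I-a\|_\infty<1 .
\end{equation}
Let $V$ be a section in $L^2\cap L^{r'}$. The series $W=\sum_{n\ge0}(\Pi(I-a))^n\Pi V$ converges in $L^2\cap L^{r'}$, and
$$
\Pi W=W,\qquad\Pi aW=\Pi V,\qquad\|W\|_{r'}\lesssim\|V\|_{r'} .
$$
Apply \eqref{approx} to $h=\mathcal R^*W$, with $q=r'$. Then $dv_\epsilon\to W$ in $L^2$. Since $r'<2$, Theorem \ref{compar} gives
$$
\|L_a^{1/2}v_\epsilon\|_{r'}\lesssim\|Av_\epsilon\|_{r'}\lesssim\|W\|_{r'}\lesssim\|V\|_{r'} .
$$
Consequently, for all $f\in\F$,
$$
|\langle df,V\rangle|=|\langle df,aW\rangle|=\lim_{\epsilon\to0}|\E_a(f,v_\epsilon)|\lesssim\|L_a^{1/2}f\|_r\,\|V\|_{r'} .
$$
Hence $L_a$ satisfies $(R_r)$.

If $\|I-a\|_\infty$ is small, \eqref{small} holds with $r=p$. In general, replace $a$ by $a/\kappa$, which only multiplies $L_a$ by a constant. Then $\|I-a\|_\infty\le1-\kappa^{-2}$, and \eqref{small} holds for $r$ close to $2$. \fin

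\end{document}
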